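\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exem}[theo]{Example}
\newtheorem{ques}[theo]{Question}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}

\title{Small pinching constants of Bazaikin spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
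Let $\delta(M)$ be the supremum of the numbers $\delta$ for which the closed manifold $M$ carries a metric with $\delta\le K\le 1$. We construct a sequence of simply connected positively curved $13$-manifolds, all of them Bazaikin spaces, along which $\delta(M)$ tends to zero. Thus positive curvature does not imply the existence of a metric whose pinching depends only on the dimension. We also show that on a Bazaikin space, every action of a $4$-torus preserving a positively curved metric has the equivariant cohomology of a standard one.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed manifold admitting a metric of positive sectional curvature. A metric on $M$ is \emph{$\delta$-pinched} if its sectional curvature satisfies $\delta\le K\le1$. We consider the smooth invariant
$$\delta(M)=\sup\{\delta>0:\ M\text{ carries a $\delta$-pinched metric}\}.$$

When $M$ is simply connected, the sphere theorem gives $\delta(M)\le\frac14$ unless $M$ is a sphere \cite{BS09}. In odd dimensions, U.~Abresch and W.~Meyer \cite{AM96} lowered this bound to $\frac14(1+10^{-6})^{-2}$ for manifolds not homeomorphic to a sphere. Much smaller constants occur for the known examples, such as the value $1/37$ found by T.~P\"uttmann \cite{Pu99}. But they are computed for special metrics, so they bound $\delta(M)$ only from below. This leaves the following problem (see for instance \cite{AIM}).

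\begin{ques}\label{q1}
Is there a constant $\delta(n)>0$ such that every closed positively curved $n$-manifold carries a $\delta(n)$-pinched metric?
\end{ques}

For fixed $n$ and $\delta$, there are only finitely many simply connected $\delta$-pinched $n$-manifolds if $n$ is even (J.~Cheeger \cite{Ch70}), and only finitely many with finite $\pi_2$ in general (A.~Petrunin and W.~Tuschmann \cite{PT99}, F.~Fang and X.~Rong \cite{FR99}). An infinite family of positively curved manifolds of either kind would therefore answer Question~\ref{q1}. To our knowledge the literature contains no such family. The products of spheres and homotopy spheres proposed recently in \cite{BH26,GFL26,GG26}, which we do not use, are finite in number in each dimension. The classical infinite families, in dimensions $7$ and $13$, have $\pi_2=\Z$. No finiteness theorem applies to them, since infinitely many Aloff--Wallach spaces are uniformly pinched \cite{Pu99}.

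We study the family in dimension $13$. A \emph{pairing} is one of the fifteen partitions of $\{1,\dots,6\}$ into three pairs. Call $q\in\Z^6$ \emph{admissible} if
\begin{itemize}
\item the $q_i$ are odd and their sum is zero;
\item for each pairing, the three sums $q_i+q_j$ have greatest common divisor $2$;
\item $q_i+q_j>0$ for $1\le i<j\le5$.
\end{itemize}
The circle $\{\mathrm{diag}(z^{q_1},\dots,z^{q_6})\}/\{\pm1\}$ then acts freely on
$$E=\SU(6)/\Sp(3).$$
The quotient $B_q$ is a \emph{Bazaikin space}. It is simply connected, has the rational cohomology of $\C P^2\times S^9$, and admits positive curvature \cite{Ba96,FZ09}. Question~\ref{q1} contains the following special case.

\begin{ques}\label{q2}
Is $\delta(B_q)$ bounded below independently of $q$?
\end{ques}

Our first theorem answers both questions in the negative.

\begin{theo}\label{main}
There is a sequence of admissible vectors $q^{(n)}$, whose directions converge to that of $(0,0,0,0,1,-1)$, such that
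$$\lim_{n\to\infty}\delta\big(B_{q^{(n)}}\big)=0 .$$
\end{theo}

\begin{coro}
For every $\delta>0$, there are infinitely many closed simply connected $13$-manifolds which admit positive sectional curvature but no $\delta$-pinched metric.
\end{coro}

\begin{rema}
The theorem concerns all metrics on $B_{q^{(n)}}$, with no symmetry assumption. Its proof uses a compactness argument and gives no rate of convergence.
\end{rema}

\begin{rema}
The vectors $q^{(n)}$ are subject to arithmetic conditions. The reason is that the topological invariants of $B_q$, computed by L.~Florit and W.~Ziller \cite{FZ09} (see \cite{FS26} for the classification), are partly residue classes. In general they do not visibly determine the direction of $q$.
\end{rema}

The second theorem is a step in the proof of the first. Let $T_0$ be the diagonal torus of $\SU(6)$ divided by $\{\pm1\}$. It has dimension $5$ and acts effectively on $E$.

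\begin{theo}\label{rank}
Let a torus $T$ of dimension at least $5$ act smoothly and effectively on $E$. Suppose that a circle $S\subset T$ acts freely, that $E/S$ is diffeomorphic to a Bazaikin space, and that $T/S$ preserves a positively curved metric on $E/S$. Then there is an isomorphism $T\cong T_0$ under which the rings $H^*_T(E;\Z)$ and $H^*_{T_0}(E;\Z)$, and the equivariant Pontryagin classes $p_1$ and $p_2$, correspond.
\end{theo}

Our starting point is P.~Jammes's study \cite{Ja04} of small eigenvalues on collapsing principal torus bundles. He treats the Euler class of such a bundle as a linear map, which is integral and whose norm is controlled by the curvature. He then obtains extreme behaviour by collapsing along a direction with prescribed Diophantine properties. Here the bound on the Euler class restricts the directions along which pinched manifolds can collapse, and the extreme examples come from approximating an irrational $11$-adic direction. The reduction of a collapsing sequence to quotients of one torus action is due to Petrunin and Tuschmann \cite{PT99}. The use of binary codes in Theorem~\ref{rank} comes from B.~Wilking \cite{Wi03}. For related arguments on isotropy weights and on Bazaikin spaces, see \cite{KWW22} and \cite{KS19}.

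Our method leaves two questions open.

\begin{ques}
Does $\delta(B_q)$ tend to zero for $q=(1,1,1,1,p,-p-4)$ as $p\to\infty$?
\end{ques}

\begin{ques}
Is $\delta$ bounded below on the positively curved Eschenburg spaces?
\end{ques}

The next two sections are preliminary. In Section~\ref{topo} we attach four polynomials to a torus action on $E$ and use them to compute invariants of its circle quotients.

In Section~\ref{geom} we show that a uniformly pinched sequence of Bazaikin spaces consists, after extraction, of quotients of a single action, by circles whose limiting direction acts without zeros.

Section~\ref{large} proves Theorem~\ref{rank}.

In Section~\ref{arith} we construct Bazaikin spaces which are not quotients of any given actions of rank at most $4$, and whose invariants almost determine $q$.

Finally, Theorem~\ref{main} is proved in Section~\ref{final}.

\section{Topology of circle quotients}\label{topo}

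Let $T=\ft/\Lambda$ act smoothly and effectively on $E$. We identify $H^{2j}(BT;\Z)$ with the group $A_j$ of homogeneous polynomials of degree $j$ on $\Lambda$ with integer coefficients, and put $A=\bigoplus A_j$.

The ring $H^*(E;\Z)$ is an exterior algebra on generators $x_5$ and $x_9$ \cite{MT91}. For parity reasons, both are transgressive in the Serre spectral sequence of $E\to E_T\to BT$. Their transgressions are a polynomial $C\in A_3$ and the class modulo $C$ of a polynomial $D\in A_5$. The kernel of $A\to H^*_T(E;\Z)$ is the ideal $(C,D)$, and the same holds with coefficients in a field. If $C,D$ is a regular sequence, this map is onto. In all cases $H^4_T(E;\Z)=A_2$ and $H^8_T(E;\Z)=A_4/CA_1$.

\begin{defi}
The \emph{polynomials of the action} are $(C,D,P,R)$, where $P\in A_2$ and $R\in A_4$ represent the equivariant Pontryagin classes $p_1$ and $p_2$ of $TE$.
\end{defi}

For a primitive $v\in\Lambda$, let $S_v$ be the circle it generates.

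\begin{lem}\label{inv}
Consider two actions on $E$, with polynomials $(C,D,P,R)$ and $(C',D',P',R')$. Suppose that $S_v$ and $S_{v'}$ act freely and have diffeomorphic quotients. Then $|C(v)|=|C'(v')|$. Calling this number $s$, we have, after possibly replacing $v$ by $-v$,
$$P(v)=P'(v'),\qquad R(v)\equiv R'(v')\pmod s,\qquad D(v)\equiv D'(v')\pmod s .$$
\end{lem}

\begin{proof}
Let $W=E/S_v$. The Euler class $u$ of $E\to W$ generates $H^2(W;\Z)=\Z$. Restrict the spectral sequence from $T$ to $S_v$. We find $H^4(W;\Z)=\Z u^2$ and $H^8(W;\Z)=(\Z/s)u^4$, and the transgressions are $C(v)u^3$ and $D(v)u^5$. Moreover $p_1(W)=P(v)u^2$ and $p_2(W)=R(v)u^4$.

A diffeomorphism of the quotients preserves $u$ up to sign, so it lifts to an isomorphism of circle bundles, up to orientation of the fibre. The lift preserves $x_5$ and $x_9$ up to sign. Since $D$ is odd while $P$ and $R$ are even, the remaining sign is absorbed by $v\mapsto -v$.
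\end{proof}

Put $\cZ=\{\xi\in\ft:\ C(\xi)=D(\xi)=0\}$.

\begin{lem}\label{zero}
\leavevmode
\begin{enumerate}
\item The complex zero set of $(C,D)$ is the union of the complexified isotropy algebras. In particular, $\xi\in\cZ$ if and only if the vector field of $\xi$ on $E$ has a zero.
\item $P>0$ on $\cZ\setminus\{0\}$.
\item If $C$ and $D$ are nonzero and coprime, the fixed set $E^U$ of any subtorus $U$ is connected or empty.
\end{enumerate}
\end{lem}

\begin{proof}
Restriction to an orbit shows that $C$ and $D$ vanish on each isotropy algebra. Conversely, by the localization theorem \cite{AP93}, the module $H^*_T(E;\C)$ is supported on the union of the complexified isotropy algebras. So is its submodule $A_\C/(C,D)$. This gives (1).

On an isotropy algebra, $P$ is the sum of the squares of the isotropy weights. The isotropy representation is faithful, which gives (2).

For (3), let $\mathfrak p\subset A_\Q$ be the ideal of the Lie algebra of $U$, and assume $E^U\neq\emptyset$. The localization theorem gives
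\begin{equation}\label{loc}
\big(A_\Q/(C,D)\big)_{\mathfrak p}\cong H^*_T(E^U;\Q)_{\mathfrak p}.
\end{equation}
The left side is a local ring, and each component of $E^U$ gives a nonzero direct factor of the right side.
\end{proof}

\begin{exem}\label{std}
For the standard action of $T_0$ we have
$$\ft_0=\Big\{x\in\R^6:\sum x_i=0\Big\},\qquad \Lambda_0=\ft_0\cap\big(\Z^6\cup(\Z+\tfrac12)^6\big),$$
and $B_q=E/S_{q/2}$. Let $\sigma_j$ be the elementary symmetric functions of $x_1,\dots,x_6$. In the fibration $E\to B\Sp(3)\to B\SU(6)$, the generators transgress to $c_3$ and $c_5$ \cite{MT91}. Also $(TE\otimes\C)\oplus\C$ is the equivariant product bundle with fibre $\bigwedge^2\C^6$, whose total Chern class is $\prod_{i<j}(1+x_i+x_j)$. Hence, over $\Z[\frac12]$,
\begin{equation}\label{stdpol}
\begin{gathered}
C_0=\sigma_3,\qquad P_0=-4\sigma_2=2|x|^2,\\
D_0\equiv\sigma_5,\qquad R_0\equiv6\sigma_2^2-2\sigma_4\pmod{\sigma_3},
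\end{gathered}
\end{equation}
in agreement with \cite{FZ09}.

The equations $\sigma_3=\sigma_5=0$ say that $\prod(X-x_i)$ is even. So $\cZ$ is the union of the fifteen $3$-dimensional spaces
$$\Pi_\tau=\{x:\ x_i+x_j=0\text{ for all }\{i,j\}\in\tau\},$$
where $\tau$ runs over the pairings. Finally, abelian subgroups of $\Sp(3)$ lie in maximal tori, so every stabilizer of this action embeds in a $3$-torus.
\end{exem}

\section{Geometry of pinched circle quotients}\label{geom}

We use the structure theory of K.~Fukaya \cite{Fu88} and of Cheeger, Fukaya and Gromov \cite{CFG92}, together with Rong's control of the curvature of invariant metrics \cite{Ro96}. The simply connected case takes the following form; see also \cite{PT99} and \cite[\S3]{Ro02}.

\begin{theo}[\cite{Fu88,CFG92,Ro96}]\label{cfg}
Let $(M_i,g_i)$ be closed simply connected $\delta$-pinched $n$-manifolds whose volumes tend to zero, and let $G=\SO(n)$. After passing to a subsequence, there exist a closed Riemannian $G$-manifold $Y$, a torus $T'$ and a constant $c$ with the following properties. For each $i$, the frame bundle $F_i\to M_i$ of a smoothing of $g_i$ carries a free $T'$-action commuting with $G$, and a $G\times T'$-invariant metric, such that:
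\begin{enumerate}
\item the induced action of $T'$ on $M_i$ preserves a metric with $\delta/2\le K\le2$;
\item $F_i/T'$ is $G$-equivariantly identified with $Y$, and the projection $\pi_i:F_i\to Y$ satisfies $|\nabla d\pi_i|\le c$ and $c^{-1}|V|\le|d\pi_i(V)|\le c|V|$ for $V$ orthogonal to the fibres;
\item the diameter of $F_i$ is at most $c$, and the vector field of any $\zeta\in\mathfrak g$ has length at least $c^{-1}|\zeta|$ everywhere.
\end{enumerate}
\end{theo}

\begin{prop}\label{limit}
Let $W_i$ be pairwise non-diffeomorphic Bazaikin spaces which all carry $\delta$-pinched metrics. After passing to a subsequence, there are an effective action of a torus $T$ on $E$ and primitive vectors $v_i\in\Lambda$ such that:
\begin{enumerate}
\item $S_{v_i}$ acts freely and $E/S_{v_i}$ is diffeomorphic to $W_i$;
\item $T/S_{v_i}$ preserves a positively curved metric on $E/S_{v_i}$;
\item $v_i/|v_i|$ converges to a vector $\xi\notin\cZ$.
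\end{enumerate}
\end{prop}

\begin{proof}
By Myers's theorem and Cheeger's finiteness theorem the volumes tend to zero, so Theorem~\ref{cfg} applies.

\emph{A single action.} The group $L=H^2_G(Y;\Z)$ does not depend on $i$. It equals $H^2_{G\times T'}(F_i;\Z)=H^2_{T'}(W_i;\Z)$, so there is an exact sequence
\begin{equation}\label{exact}
0\to H^2(BT';\Z)\xrightarrow{\ e_i\ }L\to H^2(W_i;\Z)=\Z\to0 .
\end{equation}
Here $e_i$ is the equivariant Euler class of $F_i\to Y$, viewed as a linear map as in \cite[\S2]{Ja04}. Let $T$ be the torus with character group $L$. The transpose of $e_i$ is a surjection $\rho_i:T\to T'$ whose kernel is a circle $S_{v_i}$.

Equivariant circle bundles over $Y$ are classified by $L$ \cite[Appendix~C]{GGK02}. Hence there is a $G$-equivariant principal $T$-bundle $Z\to Y$ in which each character $\lambda\in L$ gives the circle bundle of class $\lambda$. By the same classification, $F_i\cong Z/S_{v_i}$ equivariantly. It follows that $G\times S_{v_i}$ acts freely on $Z$, and that $Z/G$ is a $T$-manifold and a principal circle bundle over $W_i$. By \eqref{exact}, the Euler class of this bundle generates $H^2(W_i;\Z)$. Thus $Z/G$ is diffeomorphic to $E$, and (1) and (2) hold.

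\emph{The Euler class is bounded.} For $a\in\ft'$, let $\|a\|_i$ be the length of its Killing field $X$ at a fixed point of $F_i$. Below, $c_1,c_2,\dots$ are positive constants independent of $i$.

Differentiating $d\pi_i(X)=0$ shows that the horizontal part of $\nabla_VX$ has norm at most $c^2|V||X|$, for every $V$. If $V$ is vertical, then $\nabla_VX$ is horizontal, because $T'$ is abelian. Since $\nabla X$ is skew, we get $|\nabla X|\le c_1|X|$. The diameter bound now gives
\begin{equation}\label{compare}
c_2^{-1}\|a\|_i\le|X|\le c_2\|a\|_i\quad\text{on }F_i .
\end{equation}
Let $\Omega_i$ be the curvature of the connection orthogonal to the fibres. For horizontal $V,V'$, the inner product of $X$ with the vertical vector defined by $\Omega_i(V,V')$ is $\pm2\langle\nabla_VX,V'\rangle$. Therefore $\|\Omega_i\|_i\le c_3$ pointwise on $Y$.

As $G$ is connected and semisimple, $L\otimes\R=H^2(Y;\R)$. Up to a universal constant, $e_i(\lambda)$ is the class of $\lambda\circ\Omega_i$. The maps $e_i$ are thus uniformly bounded, and so are their transposes. For a fixed norm on $\ft$, this means
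\begin{equation}\label{euler}
\|\rho_i(\eta)\|_i\le c_4|\eta|\qquad(\eta\in\ft).
\end{equation}

\emph{The limiting direction.} Pass to a subsequence with $v_i/|v_i|\to\xi$. Since $\rho_i(v_i)=0$, inequality \eqref{euler} gives $\|\rho_i(\xi)\|_i\to0$.

Suppose that the vector field of $\xi$ vanishes at a point of $Z/G$. At some $z\in Z$ it then agrees with the field of some $\zeta\in\mathfrak g$. We have $\zeta\ne0$ because $T$ acts freely on $Z$, and $\zeta$ does not depend on $i$. At the image of $z$ in $F_i$, the field of $\rho_i(\xi)$ has length at least $c^{-1}|\zeta|$. By \eqref{compare}, this contradicts $\|\rho_i(\xi)\|_i\to0$.

So the field of $\xi$ has no zero. If the action on $E$ has a kernel, we divide by it; the kernel meets each $S_{v_i}$ trivially, and its Lie algebra does not contain $\xi$. Lemma~\ref{zero}(1) then gives (3).
\end{proof}

\section{Large torus actions and positive curvature}\label{large}

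In this section we prove Theorem~\ref{rank}. Write $W=E/S$ and $T'=T/S$. The stabilizer in $T$ of $x\in E$ maps isomorphically onto the stabilizer in $T'$ of its image $\bar x\in W$. As representations of this group, $T_xE=T_{\bar x}W\oplus\R$.

We need four results on a closed positively curved manifold of dimension $n\ge2$.
\begin{itemize}
\item The inclusion of a closed totally geodesic submanifold of codimension $k$ is $(n-2k+1)$-connected (Wilking \cite{Wi03}).
\item Two closed totally geodesic submanifolds meet if their dimensions add up to at least $n$ (Frankel \cite{Fr61}).
\item An isometric torus action has an orbit of dimension at most $1$ (Berger; see \cite{GS94}).
\item If $n=7$ and a $4$-torus acts effectively by isometries, the manifold is a sphere or a lens space (Grove and Searle \cite{GS94}).
\end{itemize}

\subsection{Isotropy weights}

\begin{fact}\label{codim}
Let $N$ be a component of the fixed set in $W$ of a nontrivial element of $T'$. Then $\dim N\le7$. If $\dim N=7$, the subgroup of $T'$ acting trivially on $N$ is infinite.
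\end{fact}

\begin{proof}
The codimension of $N$ is even. If it is $4$, the inclusion is $6$-connected, and Poincar\'e duality on $N$ gives
$$0=b_5(W)=b_5(N)=b_4(N)=b_4(W)=1 .$$
If it is $2$, the same argument applies with $b_7$ in place of $b_5$.

If $\dim N=7$, the inclusion is $2$-connected, so $b_2(N)\ge1$. Then $N$ is not a sphere or a lens space, and $T'$, which has dimension at least $4$, cannot act on $N$ with finite kernel.
\end{proof}

Call $x\in E$ a \emph{vertex} if its orbit has dimension at most $2$. Vertices exist by Berger's theorem. Let $\langle\cdot,\cdot\rangle$ be the symmetric bilinear form on $\ft$ with $\langle\xi,\xi\rangle=P(\xi)$.

\begin{fact}\label{weights}
We have $\dim T=5$. The stabilizer $H$ of a vertex is a $3$-torus. For a suitable basis $\beta_1,\beta_2,\beta_3$ of its character group, the nonzero isotropy weights are, up to sign,
$$\beta_1,\quad\beta_2,\quad\beta_3,\quad\beta_1-\beta_2,\quad\beta_2-\beta_3,\quad\beta_1-\beta_3 .$$
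\end{fact}

\begin{proof}
We have $\dim H\ge\dim T-2\ge3$. The identity component $H^\circ$ acts faithfully on $T_{\bar x}W=\R\oplus\C^6$, with weights $\alpha_1,\dots,\alpha_6$, some possibly zero. Its elements of order at most $2$ form a binary code of length $6$ and dimension $\dim H$. By Fact~\ref{codim}, the minimum distance is at least $3$. The Hamming balls of radius $1$ are disjoint, so $7\cdot2^{\dim H}\le2^6$. Hence $\dim H=3$ and $\dim T=5$.

Consider the reductions of the $\alpha_j$ in $\F_2^3$. Each $2$-dimensional subspace contains at most three of them, counted with multiplicity. None is zero, since otherwise we would get a code of length $5$, whereas $6\cdot2^3>2^5$. No two are equal, since otherwise the three subspaces through this vector would contain at most five weights in all. So they are six of the seven nonzero vectors. In particular the $\alpha_j$ are nonzero and distinct up to sign. The group $H$ thus preserves each weight space, and the $\alpha_j$ extend to characters of $H$. The remaining line is tangent to the orbit, and $H$ fixes it.

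Take three weights that are independent over $\Q$. Their common kernel is finite. Suppose it contains $g\ne1$, and let $N$ be the fixed component of $g$ through $\bar x$. Then $\dim N\ge7$, and the subgroup acting trivially on $N$ lies in this finite kernel. This contradicts Fact~\ref{codim}. So any three independent weights generate the character group of $H$. Hence $H$ is connected, and every determinant of three weights is $0$ or $\pm1$.

Choose weights $\beta_1,\beta_2,\beta_3$ whose reductions form a basis with sum the missing vector of $\F_2^3$. Up to sign, the other three are $\beta_1\pm\beta_2$, $\beta_2\pm\beta_3$ and $\beta_1\pm\beta_3$. After changing signs of the $\beta_j$, the first two are differences. The third is then a difference as well, since otherwise these three would have determinant $\pm2$.
\end{proof}

Let $n_1,n_2,n_3$ be the basis of $\Lambda\cap\mathfrak h$ dual to the $\beta_j$, and put $n_4=-n_1-n_2-n_3$. The following properties are read off from the weights.
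\begin{itemize}
\item $\langle n_a,n_a\rangle=3$, and $\langle n_a,n_b\rangle=-1$ for $a\ne b$.
\item Each weight vanishes on two of the $n_a$ and takes the values $1$ and $-1$ on the other two. Each pair $\{n_a,n_b\}$ spans the kernel of one weight.
\item At most three weights vanish on a nonzero vector of $\mathfrak h$, with equality exactly for the multiples of the $n_a$.
\end{itemize}

\subsection{The isotropy algebras}

All isotropy algebras have dimension at most $3$. By Lemma~\ref{zero}, $C$ and $D$ are nonzero and coprime, and fixed sets of subtori are connected. The components of the zero set of $(C,D)$ have dimension exactly $3$, so they are the complexified isotropy algebras of vertices. We call these isotropy algebras \emph{planes}.

The orbit of a vertex is a component of $E^H$, hence all of $E^H$. The right side of \eqref{loc} for $U=H$ is therefore a field, so each plane has multiplicity one. By B\'ezout's theorem there are exactly $15$ planes, and the complete intersection ideal $(C,D)\subset A_\Q$ is radical.

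Call a \emph{node} a primitive vector of $\Lambda$, taken up to sign, whose circle has an $8$-dimensional fixed set in $E$. Every node lies in a plane. By connectedness of fixed sets, the nodes in a given plane are exactly its four vectors $n_a$.

For a $3$-element subset $I\subset\{1,\dots,6\}$, let $n_I\in\Lambda_0$ have entries $\frac12$ on $I$ and $-\frac12$ elsewhere. Up to sign there are ten such vectors. They generate $\Lambda_0$, and for the form $P_0$ we have $\langle n_I,n_J\rangle=2|I\cap J|-3$.

\begin{fact}\label{segre}
There is a linear isomorphism $\ft\to\ft_0$ which takes the nodes to the $n_I$, the planes to the $\Pi_\tau$, and $P$ to $P_0$.
\end{fact}

\begin{proof}
Let $r$ be the number of nodes. The fixed sets of two nodes project to totally geodesic $7$-manifolds in $W$, which meet by Frankel's theorem. So any two nodes lie in a common plane, and their inner product is $\pm1$.

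They lie in at most two planes. Indeed, the $2$-torus they generate has a connected $4$-dimensional fixed set in $E$, on which $T$ acts with cohomogeneity one, and such an action has at most two singular orbits. Counting pairs of nodes in planes gives $\binom r2\ge 15\cdot6/2$, that is, $r\ge10$.

The Gram matrix $\mathsf M$ of the nodes is symmetric of rank at most $5$, with $\operatorname{tr}\mathsf M=3r$ and $\operatorname{tr}\mathsf M^2=r^2+8r$. The Cauchy--Schwarz inequality for its eigenvalues gives $9r^2\le5(r^2+8r)$, that is, $r\le10$. So $r=10$ and equality holds: $\mathsf M$ has five nonzero eigenvalues, all equal to $6$. In particular the nodes span $\ft$, and $P$ is positive definite.

The matrix $\mathsf M-3\,\mathrm{Id}$ has zero diagonal, entries $\pm1$ elsewhere, and square $9\,\mathrm{Id}$. Such a matrix of order $10$ is unique up to simultaneous permutations and sign changes of rows and columns \cite{LS66}. (Once the first row is normalized, the rest describes the unique strongly regular graph with parameters $(9,4,1,2)$.) The same reasoning applies to the $n_I$. The two Gram matrices thus agree after relabelling, which gives an isometry $(\ft,P)\to(\ft_0,P_0)$ matching nodes with the $n_I$.

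The nodes of a plane now become $n_{I_1},\dots,n_{I_4}$, with sum zero and with $|I_a\cap I_b|=1$ for $a\neq b$. Each index lies in exactly two of the $I_a$. Pair the index in $I_a\cap I_b$ with the index in $I_c\cap I_d$ whenever $\{a,b,c,d\}=\{1,2,3,4\}$. For this pairing $\tau$, all four nodes lie in $\Pi_\tau$. Since there are $15$ planes, every $\Pi_\tau$ occurs.
\end{proof}

From now on we identify $\ft$ with $\ft_0$. Then $\Lambda_0\subset\Lambda$.

\subsection{Integral structure}

\begin{fact}\label{lattice}
$\Lambda=\Lambda_0$.
\end{fact}

\begin{proof}
The relation $p_1\equiv w_2^2\pmod2$ shows that $P$ is the square of a linear form modulo $2$. So its mixed coefficients are even, and $\langle\cdot,\cdot\rangle$ is integral on $\Lambda$. On $\Lambda_0$ this form has determinant $2^5\cdot6/4=48$. Hence $\Lambda/\Lambda_0$ is a $2$-subgroup of the discriminant group of $\Lambda_0$, whose $2$-part has order $16$.

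Let $(\epsilon_i)$ be the standard basis of $\R^6$. The fifteen vectors $\frac12(\epsilon_i-\epsilon_j)$, $i<j$, have integral inner product with $\Lambda_0$. Modulo $\Lambda_0$ they are distinct and of order $2$, so they represent all nonzero elements of the $2$-part. Each lies in some $\Pi_\tau$. But $\Lambda\cap\Pi_\tau$ is generated by nodes, so it is contained in $\Lambda_0$. Thus none of these vectors lies in $\Lambda$.
\end{proof}

\begin{fact}\label{equal}
$C=\pm C_0$, and $D\equiv\pm D_0$, $R\equiv R_0$ modulo $CA$.
\end{fact}

\begin{proof}
The ideal $(\sigma_3,\sigma_5)$ is a complete intersection of degree $15$ with $15$ components, so it is radical. Hence $(C,D)=(C_0,D_0)$ over $\Q$.

Every stabilizer of $T$ embeds in a $3$-torus. Indeed, by Berger's theorem each component of its fixed set in $W$ contains the image of a vertex. Let $p$ be a prime. By Quillen's theorem \cite[Theorem~7.7]{Qu71}, the Krull dimension of $H^*_T(E;\F_p)$ is the largest rank of an elementary abelian $p$-subgroup with a fixed point, so it is at most $3$. This ring is finite over its subring $A_{\F_p}/(C,D)$. Therefore $C\ne0$ and $D\notin(C)$ modulo every prime. By Example~\ref{std}, the same is true of $C_0$ and $D_0$.

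So $C$ and $C_0$ are primitive and proportional, and $C=\pm C_0$. By Gauss's lemma the groups $A_j/CA_{j-3}$ are torsion free. The classes of $D$ and $D_0$ in $A_5/CA_2$ are primitive and proportional, so they agree up to sign.

Write the points of a plane as $(a,-a,b,-b,c,-c)$. Its nodes are $(a,b,c)=(\pm\frac12,\pm\frac12,\pm\frac12)$. The weights are determined by their values on the nodes, so up to sign they are $a\pm b$, $a\pm c$, $b\pm c$. These are also the weights of the standard action. Hence $R-R_0$ vanishes on all planes. Having degree $4$, it is a multiple of $C$.
\end{proof}

Since $C,D$ is a regular sequence, $H^*_T(E;\Z)=A/(C,D)$, and likewise for $T_0$. Facts~\ref{segre}, \ref{lattice} and~\ref{equal} thus prove Theorem~\ref{rank}. \qed

\section{Bazaikin spaces and congruences}\label{arith}

\subsection{Excluding actions of small rank}

Call $\bar q\in\F_\ell^6$ \emph{good} if $\sigma_1(\bar q)=\sigma_3(\bar q)=0$ and $\sigma_5(\bar q)\ne0$.

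\begin{prop}\label{small}
Let $(C,D,P,R)$ be the polynomials of an action of a torus of dimension at most $4$, with $C\ne0$. For infinitely many primes $\ell$, there is a good $\bar q\in\F_\ell^6$ with the following property. If $q$ is admissible and $q\equiv\bar q\pmod\ell$, then $B_q$ is not diffeomorphic to a free circle quotient of any action with these polynomials.
\end{prop}

\begin{proof}
Consider the map $\Phi=(P,R,D)$ from the hypersurface $\{C=0\}$ to affine $3$-space. Its source has dimension at most $3$, so its fibres are finite or empty over a nonempty Zariski open set.

There is $\varepsilon>0$ such that no real point of the hypersurface satisfies $-2<P<-1$ and $|D|<\varepsilon$. Otherwise, normalizing a sequence of such points with $D\to0$, we would obtain a unit vector of $\cZ$ with $P\le0$, contrary to Lemma~\ref{zero}(2).

For $(a,b,c)\in\Q^3$, put
$$y=(-4a,\ 6a^2-2b,\ c),\qquad f(X)=X^6+aX^4+bX^2-cX .$$
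We say that $f$ is Morse if it has five distinct critical values. This condition is Zariski open, and it holds for $X^6-X$. We can therefore choose $(a,b,c)$ with $c\ne0$ so that $f$ is Morse and $\Phi^{-1}(y)$ is finite and has no real point.

Complex conjugation acts without fixed points on the finite set $\Phi^{-1}(y)$ of algebraic points. By Chebotarev's theorem, it is a Frobenius element for infinitely many primes $\ell$. For all but finitely many of these, the equations $C=0$, $\Phi=y$ have no solution over $\F_\ell$.

On the other hand, consider the curve
$$\sigma_1=\sigma_3=0,\qquad\sigma_2=a,\qquad\sigma_4=b,\qquad\sigma_5=c .$$
Its points are the ordered sets of roots of $f+t$, as $t$ varies. Since $f$ is Morse, $f+t$ has the full symmetric group as Galois group over $\C(t)$ \cite[\S4.4]{Se92}. The curve is thus geometrically irreducible. By Weil's bound it has a point $\bar x$ over $\F_\ell$ for all large $\ell$.

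Take a large prime $\ell$ with both properties, and let $\bar q=2\bar x$, which is good. Suppose that $q\equiv\bar q$ and $B_q\cong E/S_v$. Then $\ell$ divides $C_0(q/2)$. By Lemma~\ref{inv} and \eqref{stdpol}, one of $\pm v$ reduces to a solution of $C=0$, $\Phi=y$ over $\F_\ell$. This is a contradiction.
\end{proof}

\subsection{Recovering the direction}

Let $\sqrt5\in\Z_{11}$ be the square root congruent to $4$, and put
$$q^*=(1,\ 1,\ 1,\ -5,\ 1+2\sqrt5,\ 1-2\sqrt5)\equiv(1,1,1,6,9,4)\pmod{11}.$$
One checks that $\sum q_i^*=\sum(q_i^*)^3=0$, and that no sum $q_i^*+q_j^*$ is divisible by $11$. For $m\ge1$, we consider the conditions
\begin{equation}\label{adic}
q\equiv q^*\pmod{11^m},\qquad 11^{2m}\mid\sigma_3(q),\qquad 2|q|<11^{2m}.
\end{equation}

\begin{prop}\label{rigid}
Let $q$ be admissible and satisfy \eqref{adic}. Let $v\in\Lambda_0$ satisfy the conclusions of Lemma~\ref{inv} with $v'=q/2$, the polynomials on both sides being the standard ones. Then $w=2v$ has the same norm as $q$, and after a permutation $w_i=q_i$ for $i=4,5,6$.
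\end{prop}

\begin{proof}
By \eqref{stdpol}, we have $|w|=|q|$ and $\sigma_j(w)\equiv\sigma_j(q)\pmod{11^{2m}}$ for $j\le5$. Put $f_w=\prod(X-w_i)$ and $f_q=\prod(X-q_i)$. For some integer $t$,
\begin{equation}\label{shift}
f_w\equiv f_q+t\pmod{11^{2m}} .
\end{equation}

Modulo $11$, the polynomial $f_q$ is $\bar f=(X-1)^3(X-4)(X-6)(X-9)$. Its nonzero values are
$$\begin{array}{c|ccccccc}X&0&2&3&5&7&8&10\\ \hline \bar f(X)&7&10&10&3&2&6&6\end{array}$$
Suppose $11\nmid t$. Then $\bar f+t$ splits over $\F_{11}$, with at most two distinct roots, both different from $1$. These roots give at least four zeros of $\bar f'$, counted with multiplicity, and $1$ gives two more. This is impossible, as $\bar f'$ has degree $5$. So $11\mid t$, and after a permutation $w\equiv q\pmod{11}$.

For $i\le3$ let $y_i=w_i-q_1$. Let $e\ge1$ be the least $11$-adic valuation of the $y_i$, and let $s_1,s_2,s_3$ be their elementary symmetric functions. Then
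$$f_w(X+q_1)=(X^3-s_1X^2+s_2X-s_3)(h_0+h_1X+h_2X^2+X^3),$$
where $h_0$ is prime to $11$. Since $q_1\equiv q_2\equiv q_3\pmod{11^m}$, the coefficients of $X$ and $X^2$ in $f_q(X+q_1)$ are divisible by $11^{2m}$ and $11^m$ respectively. By \eqref{shift},
$$11^{2m}\mid s_2h_0-s_3h_1,\qquad 11^m\mid -s_1h_0+s_2h_1-s_3h_2 .$$

Suppose $e<m$. Then $11^{2e+1}\mid s_2$ and $11^{e+1}\mid s_1$. So the three residues $y_i/11^e$ modulo $11$ have sum zero and have the same cube. Cubing is injective on $\F_{11}$, so they all vanish, contrary to the definition of $e$.

Hence $e\ge m$, and $t\equiv f_w(q_1)\equiv0\pmod{11^{2m}}$. For $i\ge4$, it follows that $11^{2m}$ divides $f_w(q_i)$. The only factor of $f_w(q_i)$ divisible by $11$ is $q_i-w_i$. As $|q_i-w_i|\le2|q|<11^{2m}$, we conclude that $w_i=q_i$.
\end{proof}

\subsection{Existence of the parameters}

\begin{prop}\label{exist}
Let $\ell_1,\dots,\ell_n>11$ be distinct primes, and let $\bar q_j\in\F_{\ell_j}^6$ be good vectors. Let $\mathcal U\subset\ft_0$ be a nonempty open cone on which $x_1,\dots,x_5>0$. Then $\mathcal U$ contains admissible vectors $q$ of arbitrarily large norm which satisfy \eqref{adic} for some $m$, and such that $q\equiv\bar q_j\pmod{\ell_j}$ for all $j$.
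\end{prop}

\begin{proof}
Let $\Gamma=\Z^6\cap\ft_0$ and $\nu=60\,\ell_1\cdots\ell_n$. On $\Gamma\otimes\Z_{11}$ consider the linear form
$$\gamma(z)=\sum(q_i^*)^2z_i=24z_4+(20+4\sqrt5)z_5+(20-4\sqrt5)z_6 .$$
It satisfies $\gamma(q^*)=0$. Let $\mathcal Q_m$ be the set of $q\in\Gamma$ such that
\begin{gather*}
q\equiv(1,1,1,1,1,-5)\pmod{60},\qquad q\equiv\bar q_j\pmod{\ell_j}\quad(1\le j\le n),\\
q\equiv q^*\pmod{11^m},\qquad\gamma(q)\equiv0\pmod{11^{2m}} .
\end{gather*}
By the Chinese remainder theorem, $\mathcal Q_m$ is a coset of $\nu\,11^m\Gamma_m$, where
$$\Gamma_m=\{z\in\Gamma:\ \gamma(z)\equiv0\pmod{11^m}\}.$$
For $q\in\mathcal Q_m$, expanding $3\sigma_3(q)=\sum q_i^3$ around $q^*$ gives $\sigma_3(q)\equiv\gamma(q)\equiv0\pmod{11^{2m}}$.

\emph{Density.} Consider the finite subgroup $11^{-m}\Gamma_m/\Gamma$ of the torus $\ft_0/\Gamma$. A character $h\in\mathrm{Hom}(\Gamma,\Z)$ is trivial on it only if $h$ is a multiple of $\gamma$ modulo $11^m$. If this happens for infinitely many $m$, then $h\in\Z_{11}\gamma$ by compactness. Since $(20+4\sqrt5)/24$ is irrational, this forces $h=0$. By Weyl's criterion, these subgroups become equidistributed. So every point of $\ft_0$ is within distance $o(11^{2m})$ of $\mathcal Q_m$.

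Fix an open ball $U$ with closure in $\mathcal U\cap\{|x|<\frac12\}$. For large $m$, choose $q^0\in\mathcal Q_m$ within $o(11^{2m})$ of the centre of $11^{2m}U$. Consider the vectors
$$q=q^0+\nu\,11^m(a,b,-a-b,0,0,0),\qquad a,b\in\Z\cap[0,11^{m/2}).$$
They all lie in $\mathcal Q_m\cap11^{2m}U$. In particular they satisfy \eqref{adic}, their entries are odd, and $q_1,\dots,q_5>0$. No sum $q_i+q_j$ is zero, and each is less than $11^{2m}$ in absolute value. It remains to arrange the condition on greatest common divisors.

\emph{Primes dividing $11\nu$.} Every pairing has a pair inside $\{1,\dots,5\}$, whose sum is $2$ modulo $60$. So the greatest common divisor is not divisible by $4$, $3$ or $5$. It is prime to $11$ by the choice of $q^*$, and prime to $\ell_j$ because $\sigma_5(\bar q_j)\ne0$.

\emph{Other primes.} These are all at least $7$. We use an elementary sieve. Take $k$ such primes, whose product is at most $11^{12m}$, and exclude at most six residue classes modulo each. By inclusion and exclusion, at least $11^{m/2}7^{-k}-7^k$ integers of $[0,11^{m/2})$ remain. Since $k!\le11^{12m}$, we have $k=o(m)$, so this number is positive for large $m$.

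Put
$$N_1=(q_4+q_5)(q_4+q_6)(q_5+q_6),\qquad N_2=(q_1+q_4)(q_1+q_5)(q_1+q_6).$$
Here $N_1$ is fixed, and $N_2$ depends only on $a$. First choose $a$ so that no prime $p\nmid11\nu$ dividing $N_1$ divides $N_2$. This excludes three classes modulo each $p$. Next choose $b$ so that no prime $p\nmid11\nu$ dividing $N_1N_2$ divides a sum $q_i+q_j$ with $i\in\{2,3\}$ and $j\in\{4,5,6\}$. This excludes six classes modulo each $p$.

Suppose that a prime $p\nmid11\nu$ divides the three sums of a pairing. If one pair lies inside $\{4,5,6\}$, then $p\mid N_1$. Another pair then joins $\{1,2,3\}$ to $\{4,5,6\}$, and its sum is prime to $p$ by construction. Otherwise all three pairs join these two sets. Then $p\mid N_2$, and the sum of the pair containing $2$ is prime to $p$. Both cases are contradictory, so $q$ is admissible. Its norm tends to infinity with $m$.
\end{proof}

\section{Upper bound for the pinching}\label{final}

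We now prove Theorem~\ref{main}. Consider the actions on $E$ of tori of dimension at most $4$ with $C\neq0$. In a basis of $\Lambda$, their polynomials have integer coefficients, so only countably many quadruples $(C,D,P,R)$ occur. Enumerate them. By Proposition~\ref{small}, we can assign to the $j$-th quadruple a prime $\ell_j>11$ and a good vector $\bar q_j$, with the $\ell_j$ distinct.

Let $\omega=(0,0,0,0,1,-1)/\sqrt2$. It lies in the closure of the cone $\{x_1,\dots,x_5>0\}$ of $\ft_0$. By Proposition~\ref{exist}, there are admissible vectors $q^{(n)}$ such that:
\begin{enumerate}
\item $q^{(n)}\equiv\bar q_j\pmod{\ell_j}$ for $j\le n$;
\item $q^{(n)}$ satisfies \eqref{adic} for some $m$;
\item $|q^{(n)}|$ is strictly increasing, and $q^{(n)}/|q^{(n)}|\to\omega$.
\end{enumerate}
Since $p_1(B_q)=\frac12|q|^2u^2$, the spaces $W_n=B_{q^{(n)}}$ are pairwise non-diffeomorphic.

Suppose that $\delta(W_n)$ does not tend to zero. Then infinitely many $W_n$ carry $\delta$-pinched metrics, for a fixed $\delta>0$. Along a subsequence, Proposition~\ref{limit} gives an action of a torus $T$ on $E$ and vectors $v_n$ with
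$$W_n\cong E/S_{v_n},\qquad v_n/|v_n|\to\xi\notin\cZ .$$
We have $C\ne0$, because $|C(v_n)|$ is the order of the finite group $H^8(W_n;\Z)$.

Assume first that $\dim T\le4$. The polynomials of the action form the $j$-th quadruple for some $j$. For $n\ge j$, condition (1) contradicts Proposition~\ref{small}.

Hence $\dim T\ge5$. By Theorem~\ref{rank}, in the form of Facts~\ref{segre}--\ref{equal}, we may identify $\Lambda$ with $\Lambda_0$ so that the polynomials of the action are the standard ones. By Lemma~\ref{inv} and Proposition~\ref{rigid}, the vector $2v_n$ has the same norm as $q^{(n)}$, and up to sign and permutation it has the same last three entries. The first three entries of $q^{(n)}$ are $o(|q^{(n)}|)$, so the same holds for the remaining entries of $2v_n$.

It follows that $\xi$ is proportional to a permutation of $\omega$. Such a vector lies in some $\Pi_\tau$, hence in $\cZ$. This contradiction shows that $\delta(W_n)\to0$. \qed

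\end{document}
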